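# Optimal quantum equivalence and independence testing in fidelity, via pooled spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, the number of copies needed to test whether two unknown quantum states are equal or have fidelity at most $1-\varepsilon$. For states of rank at most $r$, in any dimension, it is $\Theta(\min\{r/\varepsilon^2,\ r^{3/2}/\varepsilon\})$. An optimal test only compares the empirical spectra of the two samples with that of the pooled sample. We also determine the copy complexity of independence testing in fidelity and, up to logarithms, that of testing for zero quantum mutual information.

## 1. Introduction

Let $F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1$. A tester may measure all its copies jointly and must be correct with probability at least $2/3$. We study two problems.

* **Equivalence.** Given copies of unknown states $\rho,\sigma$ on $\mathbb C^d$, distinguish $\rho=\sigma$ from $F(\rho,\sigma)\le1-\varepsilon$.
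* **Independence.** Given copies of an unknown state $\rho$ on $\mathbb C^{d_1}\otimes\mathbb C^{d_2}$ with marginals $\rho_1,\rho_2$, distinguish $\rho=\rho_1\otimes\rho_2$ from $F(\rho,\rho_1\otimes\rho_2)\le1-\varepsilon$.

### Previous results

Bădescu, O'Donnell and Wright [2] showed that $O(d/\varepsilon)$ copies suffice when $\sigma$ is *known* (certification). This is optimal by [3].

When both states are unknown, the trace-distance test of [2] gives $O(d/\varepsilon^2)$, or $O(r/\varepsilon^2)$ for rank $r$. Tomography gives $O(d^2/\varepsilon)$ [4, 5]. To our knowledge, the best lower bound was the certification bound $\Omega(d/\varepsilon)$.

Yu [6] showed that independence testing in trace distance has complexity $\tilde\Theta(d_1d_2/\varepsilon^2)$. Up to logarithms, this places the fidelity problem between $d_1d_2/\varepsilon$ and $d_1d_2/\varepsilon^2$. For $d_1=d_2=d$, Flammia and O'Donnell [7] obtained $\tilde O(d^{5/2}/\varepsilon)$, also for testing mutual information.

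Recently Seyfried, Sen and Tomamichel [8] studied both problems with single-copy measurements. Their upper bounds are $\tilde O(\min\{d^{3/2}/\varepsilon^2,d^{9/4}/\varepsilon\})$ and $\tilde O(\min\{(d_1d_2)^{3/2}/\varepsilon^2,d_1^{9/4}d_2^{3/4}/\varepsilon\})$. They ask whether, in that model, adaptive equivalence testing is harder than certification.

### New results

Throughout, $0<\varepsilon\le1/32$, and $c,C$ denote positive absolute constants.

**Theorem 1.** Let $d\ge\max\{r,2\}$. Equivalence testing for states of rank at most $r$ on $\mathbb C^d$ has copy complexity
$$\Theta\left(\min\left\{\frac r{\varepsilon^2},\ \frac{r^{3/2}}{\varepsilon}\right\}\right).$$
The upper bound uses only weak Schur sampling of the first sample, the second sample and their union.

**Theorem 2.** For $d_1\ge d_2\ge2$, independence testing has copy complexity $\Theta(\mathcal N(\varepsilon))$, where
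$$\mathcal N(\varepsilon)=\min\left\{\frac{d_1d_2}{\varepsilon^2},\ \frac{d_1^{3/2}d_2^{1/2}}{\varepsilon}\right\}.$$

**Corollary 3.** Distinguishing mutual information $0$ from mutual information at least $\varepsilon$ requires $c\,\mathcal N(\varepsilon)$ copies, and $C\,\mathcal N\big(\varepsilon/\log(d_1d_2/\varepsilon)\big)$ copies suffice. For $d_1=d_2=d$, the upper bound is $O\big((d^2/\varepsilon)\log(d/\varepsilon)\big)$.

Taking $r=d$ in Theorem 1 settles the unrestricted problem and improves both previous bounds, each by a factor of up to $\sqrt d$. In particular, with collective measurements, equivalence testing is harder than certification by a factor $\Theta(\min\{1/\varepsilon,\sqrt d\})$. There is no such gap in trace distance. We do not address the single-copy model.

### Method

The starting point is the test of Beisson, Vallet, Giremus and Ginolhac [1] for equality of low-rank Gaussian covariance matrices. They observe that matrices are equal exactly when each has the same spectrum as their average, so eigenvectors need not be estimated. They compare debiased spectra of the individual samples and the pooled sample, and calibrate the test through the *joint* fluctuations of these strongly dependent spectra.

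We carry out this plan with Young diagrams in place of sample eigenvalues. We estimate the gap
$$\operatorname{tr}f(\rho)+\operatorname{tr}f(\sigma)-2\operatorname{tr}f\big((\rho+\sigma)/2\big)$$
without bias. Because the pooled sample reuses the same copies, the first-order fluctuations cancel when $\rho=\sigma$. The case $f(x)=x^2$ is essentially the Hilbert–Schmidt test of [2]. To detect infidelity we use exponentials at all dyadic scales.

The lower bound hides a hard certification instance behind a random state of deficient rank. It is a quantum counterpart of the classical device of hiding light elements among heavy ones [9].

### Two standard tools

We use $F(\rho,\sigma)^2\le\operatorname{tr}\sqrt\rho\sqrt\sigma\le F(\rho,\sigma)$. Also, measurements cannot decrease fidelity, and some orthonormal-basis measurement preserves it (Fuchs–Caves).

Next, let $w_i,a_i,b_i\ge0$, $e_i>0$ and $H=\sum w_i(\sqrt{a_i}-\sqrt{b_i})^2$. Then
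$$\sum_i w_i\frac{(a_i-b_i)^2}{a_i+b_i+e_i}\ \ge\ \frac{H^2}{H+\sum_i w_ie_i}.\tag{1}$$
Indeed, put $x=(\sqrt a-\sqrt b)^2$ and $y=(\sqrt a+\sqrt b)^2\ge\max\{x,a+b\}$. Each fraction on the left is at least $xy/(y+e)\ge x^2/(x+e)$. Now apply Cauchy–Schwarz.

## 2. Joint fluctuations of individual and pooled estimators

For a matrix $\Lambda\succeq0$, a *sample of intensity* $\Lambda$ consists of $k\sim\mathrm{Poisson}(\operatorname{tr}\Lambda)$ copies of $\Lambda/\operatorname{tr}\Lambda$. An observable $T=(T_k)_k$ has mean
$$\mathbb E_\Lambda T=e^{-\operatorname{tr}\Lambda}\sum_k\frac{\operatorname{tr}(T_k\Lambda^{\otimes k})}{k!}.$$
Our tests use two samples of mean size $n$. Aborting when either size exceeds $100n$ adds at most $0.02$ to the error probability.

A real polynomial on Hermitian matrices can be written uniquely as $\Phi(X)=\sum_j\operatorname{tr}(K_jX^{\otimes j})$, with each $K_j$ Hermitian and permutation invariant. Let $\widehat\Phi$ be the sum, over $j$ and over all ordered $j$-tuples of distinct copies, of $K_j$ acting on that tuple. Let $\Phi^{(j)}(\Lambda)$ be the permutation-invariant operator defined by
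$$\operatorname{tr}\big(\Phi^{(j)}(\Lambda)\Delta^{\otimes j}\big)=\partial_t^j\Phi(\Lambda+t\Delta)\big|_{t=0}.$$
We apply the same definitions to the power series
$$\Phi_s(X)=\operatorname{tr}f_s(X),\qquad f_s(x)=\frac{e^{-sx}-1}{s},\qquad s>0.$$

The next lemma is a noncommutative form of the classical Poisson chaos identity. Related variance bounds are used in [10].

**Lemma 4.** If $\Phi$ is a polynomial, or a polynomial plus $\Phi_s$, then $\mathbb E_\Lambda\widehat\Phi=\Phi(\Lambda)$ and
$$\mathbb E_\Lambda\widehat\Phi^{\,2}=\sum_{j\ge0}\frac1{j!}\operatorname{tr}\big[\Lambda^{\otimes j}\Phi^{(j)}(\Lambda)^2\big].$$

*Proof.* We prove the bilinear identity
$$\mathbb E_\Lambda\widehat\Phi\,\widehat\Psi=\sum_j\frac1{j!}\operatorname{tr}\big[\Lambda^{\otimes j}\Phi^{(j)}(\Lambda)\Psi^{(j)}(\Lambda)\big],$$
which contains both claims. For $\Phi(X)=(\operatorname{tr}YX)^l/l!$, the estimator on $k$ copies is the coefficient of $t^l$ in $(I+tY)^{\otimes k}$. Moreover,
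$$\mathbb E_\Lambda\big[(I+tY)^{\otimes k}(I+uZ)^{\otimes k}\big]=e^{t\operatorname{tr}\Lambda Y}e^{u\operatorname{tr}\Lambda Z}\sum_j\frac{(tu)^j(\operatorname{tr}\Lambda YZ)^j}{j!}.$$
The $j$-th derivative of $e^{t\operatorname{tr}YX}$ at $\Lambda$ is $e^{t\operatorname{tr}\Lambda Y}t^jY^{\otimes j}$. Comparing coefficients proves the identity for powers of linear forms, and these span all polynomials.

For $\Phi_s$ we have $\|K_j\|\le s^{j-1}/j!$. Its Taylor truncations therefore have estimators of norm at most $(1+s)^k/s$ on $k$ copies, and $j$-th derivatives of norm at most $s^{j-1}e^{s\operatorname{tr}\Lambda}$. Dominated convergence finishes the proof. ∎

Define
$$R_\Phi(\Lambda)^2=\sum_{j\ge2}\frac1{j!}\operatorname{tr}\big[\Lambda^{\otimes j}\Phi^{(j)}(\Lambda)^2\big].$$
Take independent samples of intensities $A$ and $B$. Put $M=(A+B)/2$ and $\Psi(X)=2\Phi(X/2)$. The *pooled gap* of $\Phi$ is the observable
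$$T=\widehat\Phi(\text{first sample})+\widehat\Phi(\text{second sample})-\widehat\Psi(\text{both samples}).$$

**Lemma 5.** The pooled gap has mean $\Phi(A)+\Phi(B)-2\Phi(M)$. Its standard deviation satisfies
$$\operatorname{sd}(T)\le\sqrt V+R_\Phi(A)+R_\Phi(B)+R_\Psi(A+B),$$
where
$$V=\operatorname{tr}A\big(\Phi^{(1)}(A)-\Phi^{(1)}(M)\big)^2+\operatorname{tr}B\big(\Phi^{(1)}(B)-\Phi^{(1)}(M)\big)^2 .$$

*Proof.* Symmetrizing $\sum_{i+l=k}A^{\otimes i}\otimes B^{\otimes l}/(i!\,l!)$ gives $(A+B)^{\otimes k}/k!$. So, for permutation-invariant observables, the pooled sample behaves as a sample of intensity $A+B$. This gives the mean.

Split the three functions into affine Taylor parts and remainders, at $A$, $B$ and $A+B$ respectively. By Lemma 4, the estimators of the remainders have standard deviations $R_\Phi(A)$, $R_\Phi(B)$ and $R_\Psi(A+B)$.

We have $\Psi^{(1)}(A+B)=\Phi^{(1)}(M)$. Up to a constant, the affine parts therefore contribute $\Phi^{(1)}(A)-\Phi^{(1)}(M)$ summed over the first sample, plus $\Phi^{(1)}(B)-\Phi^{(1)}(M)$ summed over the second. By Lemma 4 and independence, this has variance $V$. Finally, standard deviation in a fixed state is a seminorm on Hermitian operators, whether or not they commute. ∎

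## 3. The upper bound in Theorem 1

### 3.1 The test

Weak Schur sampling on $k$ copies measures the isotypic projectors of the symmetric group $S_k$ and returns a Young diagram $\lambda$. For the polynomial $\operatorname{tr}X^j$, the operator $K_j$ is the average of the $j$-cycles. Hence $\widehat\Phi_s$ is central in the permutation algebra, and its value on outcome $\lambda$ is
$$E_s(\lambda)=\frac1s\sum_{j=1}^{k}\binom kj(-s)^j\,\frac{\chi_\lambda(j\text{-cycle})}{\chi_\lambda(\mathrm{id})},$$
where $\chi_\lambda$ is the irreducible character. Note also that $2\Phi_s(X/2)=\Phi_{s/2}(X)$.

Given $n\ge1$, set
$$\theta=\min\{2r,\sqrt n\},\qquad s_l=\frac{2^{-l}}{14\theta},\qquad \mathcal S=\{s_l:0\le l\le\lceil\log_2n\rceil\}.$$

> **Test.** Take samples of intensities $A=n\rho$ and $B=n\sigma$. Measure the Young diagrams $\lambda,\mu,\nu$ of the first, second and pooled samples. Put $T_s=E_s(\lambda)+E_s(\mu)-E_{s/2}(\nu)$. Reject if $\sum_{s\in\mathcal S}|T_s|>1080\,\theta$.

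The three measurements commute, because the pooled projectors commute with every permutation. The statistic $T_s$ is the pooled gap of $\Phi_s$.

### 3.2 Higher-order fluctuations

**Lemma 6.** If $\operatorname{rank}\Lambda\le\theta$ or $\operatorname{tr}\Lambda\le2\theta^2$, then $\sum_{l\ge0}R_{\Phi_{s_l}}(\Lambda)\le36\theta$.

By the choice of $\theta$, this applies to $A$, $B$ and $A+B$.

*Proof.* Let $x_i$ be the eigenvalues of $\Lambda$. Either hypothesis gives
$$\sum_i\min\{1,s_0x_i\}\le\theta.\tag{2}$$
Fix $s=s_l$ and put $g(x)=f_s'(x)=-e^{-sx}$. Let $Z_j$ be the sum of all $j$-cycles in $S_j$. Let $G_j$ be diagonal in the product eigenbasis, with the divided differences $g[x_{i_1},\dots,x_{i_j}]$ as entries. Then
$$\Phi_s^{(j)}(\Lambda)=Z_jG_j=G_jZ_j .$$
To check this it suffices to consider a monomial $x^p$ in place of $f_s$. In that case
$$\partial_t^j\operatorname{tr}(\Lambda+t\Delta)^p\big|_{t=0}=(j-1)!\,p\sum_{e_1+\dots+e_j=p-j}\operatorname{tr}(\Lambda^{e_1}\Delta\cdots\Lambda^{e_j}\Delta),$$
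and $p\sum_e x_1^{e_1}\cdots x_j^{e_j}$ is the divided difference of $px^{p-1}$.

Writing $y_i=sx_i$, the Hermite–Genocchi formula gives
$$|g[x_1,\dots,x_j]|=s^{j-1}\int e^{-\sum_i v_iy_i}\,dv_1\cdots dv_{j-1},\tag{3}$$
where the integral is over $v_i\ge0$ with $\sum_{i=1}^jv_i=1$.

*The term $j=2$.* For $0\le y\le z$,
$$\frac{e^{-y}-e^{-z}}{z-y}\le\frac{2e^{-y}}{1+z-y}\le\frac{2e^{-y}(1+y)}{1+z}\le\frac3{(1+y)(1+z)}.$$
Since $Z_2^2=I$, the square root of the $j=2$ term of $R_{\Phi_s}(\Lambda)^2$ is at most $3\sum_isx_i/(1+sx_i)^2$. Summing geometric series gives
$$\sum_l \frac{s_lx}{(1+s_lx)^2}\le4\min\{1,s_0x\}.$$
By (2), these terms contribute at most $12\theta$ in total.

*The terms $j\ge3$.* Let $u_i=\min\{1,y_i\}$. For $0<v\le1$ we have $\sqrt{y_i}\,e^{-vy_i}\le\sqrt{u_i/v}$. By (3) and Dirichlet's integral, the entries of $\Lambda^{\otimes j}G_j^2$ lie between $0$ and
$$\beta_j\,u_{i_1}\cdots u_{i_j},\qquad\text{where }\beta_j=\frac{s^{j-2}\pi^j}{\Gamma(j/2)^2}.$$
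Each permutation occurs in $Z_j^2$ with a coefficient in $[0,(j-1)!]$. By (2), $\sum_iu_i^p\le\theta$ for every $p\ge1$. Also, since $\theta\ge1$,
$$\sum_{\kappa\in S_j}\theta^{\operatorname{cyc}\kappa}=\theta(\theta+1)\cdots(\theta+j-1)\le j!\,\theta^j,$$
where $\operatorname{cyc}$ counts cycles. Therefore
$$\frac1{j!}\operatorname{tr}\big[\Lambda^{\otimes j}G_j^2Z_j^2\big]\le\beta_j(j-1)!\,\theta^j\le s^{j-2}(7\theta)^j.$$
The last step uses $(j-1)!/\Gamma(j/2)^2\le2^j\sqrt j/5$. This follows from the duplication formula and $\Gamma(x+\frac12)\le\sqrt x\,\Gamma(x)$.

Since $7s\theta\le1/2$, the sum over $j\ge3$ is at most $686\,s\theta^3=49\theta^22^{-l}$. The square roots of these bounds sum over $l$ to at most $24\theta$. ∎

If $\rho=\sigma$, then $\mathbb ET_s=0$ and $V=0$. Lemmas 5 and 6 give $\mathbb E\sum_s|T_s|\le108\theta$. By Markov's inequality, the test rejects with probability at most $0.1$.

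### 3.3 Power

Suppose $F(\rho,\sigma)\le1-\varepsilon$ and $n\ge K\min\{r/\varepsilon^2,r^{3/2}/\varepsilon\}$, where $K$ is a large constant. Work on the support of $M$, which has dimension at most $2r$.

We use the Nussbaum–Szkoła device of weighting eigenvalues by eigenvector overlaps. Fix orthonormal eigenbases of $A$, $B$ and $M$. For every eigenpair $(a,\alpha)$ of $A$ or of $B$, and every eigenpair $(m,\eta)$ of $M$, give $(a,m)$ the weight $w=|\langle\alpha,\eta\rangle|^2$. The total weight is at most $4r$. Moreover,
$$H:=\sum w(\sqrt a-\sqrt m)^2=\|\sqrt A-\sqrt M\|_2^2+\|\sqrt B-\sqrt M\|_2^2\ge\tfrac12\|\sqrt A-\sqrt B\|_2^2\ge n\varepsilon .$$

Put
$$b_s(a,m)=f_s(a)-f_s(m)-f_s'(m)(a-m)=\int_a^m(v-a)f_s''(v)\,dv\ \ge0.$$
Since $A+B-2M=0$, the mean and the quantity $V$ of Lemma 5 are
$$J_s=\sum w\,b_s(a,m),\qquad V_s=\sum w\,a\big(f_s'(a)-f_s'(m)\big)^2 .$$
The function $f_s'$ is increasing and concave, so $0\le af_s'[a,v]\le af_s'[a,0]\le1$ for $v\ge0$. Hence
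$$a\big(f_s'(m)-f_s'(a)\big)^2=2\int_a^m af_s'[a,v]\,(v-a)f_s''(v)\,dv\le2b_s(a,m),$$
and therefore
$$V_s\le2J_s.\tag{4}$$

For each eigenvalue $m$ of $M$, let $s(m)$ be the largest $s\in\mathcal S$ with $sm\le1$. It exists because $m\le n$, and it satisfies $1/s(m)\le14\theta+2m$. Let $\mathcal G$ be the set of these scales. Since $s(m)=s_0$ unless $m>14\theta$,
$$|\mathcal G|\le1+\min\{2r,\ n/(14\theta)\}\le2\theta .$$

Take $s=s(m)$ and $u=s(a-m)$. The inequality $e^{-u}-1+u\ge u^2/(2+|u|)$ gives
$$b_s(a,m)=\frac{e^{-sm}}s(e^{-u}-1+u)\ge\frac{(a-m)^2}{e\,(2/s+|a-m|)}\ge\frac{(a-m)^2}{80(a+m+\theta)}.$$
By (1), $J:=\sum_{s\in\mathcal G}J_s\ge H^2/(80(H+4r\theta))$. Thus
$$\frac J\theta\ge c\min\left\{\frac{n\varepsilon}\theta,\ \frac{n^2\varepsilon^2}{r\theta^2}\right\}\ge c'K.$$
Here we used $n\varepsilon\ge Kr\ge K\theta/2$ and
$$\frac{n^2\varepsilon^2}{r\theta^2}=\max\left\{\frac{n\varepsilon^2}r,\ \frac{n^2\varepsilon^2}{4r^3}\right\}\ge\min\{K,K^2/4\}.$$

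The variable $\sum_{s\in\mathcal G}T_s$ has mean $J$. By (4) and Lemmas 5 and 6, its standard deviation is at most
$$\sqrt{2|\mathcal G|J}+108\theta\le2\sqrt{\theta J}+108\theta .$$
For large $K$, Chebyshev's inequality shows that it exceeds $1080\theta$ with probability at least $0.9$. Then so does $\sum_{s\in\mathcal S}|T_s|$, and the test rejects. ∎

## 4. The upper bound in Theorem 2

Let $D=d_1d_2$. Two copies of $\rho$ yield one copy of $\rho_1\otimes\rho_2$, so Theorem 1 gives the bound $O(D/\varepsilon^2)$. It remains to treat $\varepsilon\le\sqrt{d_2/d_1}$. Take
$$n=\lceil Kd_1^{3/2}d_2^{1/2}/\varepsilon\rceil\ge d_1^2 .$$
As in [7, 8], we first learn the marginals approximately. We then measure a weighted pooled gap. We use the following result.

**Relative-error tomography** (Pelecanos, Spilecki, Tang and Wright [5]). From $n$ copies of a $d$-dimensional state $\tau$, one can compute $\hat\tau$ such that, with probability at least $0.99$, every unit vector $w$ satisfies
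$$|\langle w|\hat\tau-\tau|w\rangle|\le C\sqrt{\tfrac dn\left(\langle w|\tau|w\rangle+\tfrac dn\right)}.$$

We may take $\hat\tau$ Hermitian. The right side is at most $\frac12\langle w|\tau|w\rangle+C'd/n$. So $P=2\hat\tau+2C'(d/n)I$ satisfies $\tau\preceq P\preceq C''(\tau+\frac dnI)$.

Compute such matrices $P_1,P_2$ for the two marginals, and condition on success. Set
$$A=n\rho,\qquad B=n\rho_1\otimes\rho_2,\qquad \Sigma=nP_1\otimes P_2+I.$$
Then $B+I\preceq\Sigma\preceq C(B+E)$, where
$$E=n\left(\rho_1+\tfrac{d_1}nI\right)\otimes\left(\rho_2+\tfrac{d_2}nI\right)-B+I\succ0,\qquad \operatorname{tr}E\le4d_1^2 .$$
In an eigenbasis of $\Sigma$, with eigenvalues $\gamma_i\ge1$, define
$$\Phi(X)=\sum_{i,l}\frac{|X_{il}|^2}{\gamma_i+\gamma_l}.$$
This is the Bures $\chi^2$ form used in [2], up to normalization. On fresh samples of intensities $A$ and $B$, measure the pooled gap $T$ of $\Phi$. Reject if $T>20D$.

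*Mean and variance.* Let $\Delta=A-B$ and $Q=\Phi(\Delta)$. Then $\mathbb ET=Q/2$. Let $G$ solve $\Sigma G+G\Sigma=\Delta$, so that $Q=2\operatorname{tr}\Sigma G^2\ge\|G\|^2$. In Lemma 5,
$$V=\operatorname{tr}(A+B)G^2=2\operatorname{tr}BG^2+2\operatorname{tr}\Sigma G^3\le Q+Q^{3/2}.$$
Next, $\Phi^{(2)}=2\,\mathrm{Swap}\cdot(\Sigma\otimes I+I\otimes\Sigma)^{-1}$, and higher derivatives vanish. Hence
$$R_\Phi(\Lambda)^2=2\sum_{i,l}\frac{\Lambda_{ii}\Lambda_{ll}}{(\gamma_i+\gamma_l)^2}\le(\operatorname{tr}\Sigma^{-1}\Lambda)^2.$$
The same bound holds for $\Psi=\Phi/2$. By Cauchy–Schwarz,
$$\operatorname{tr}\Sigma^{-1}(A+B)\le2D+\sum_i|\Delta_{ii}|/\gamma_i\le2D+\sqrt{2DQ}.$$
Therefore
$$\operatorname{sd}(T)\le4D+3\sqrt{DQ}+Q^{1/2}+Q^{3/4}.\tag{5}$$
If $\rho$ is a product state, then $Q=0$ and the test rejects with probability at most $1/25$.

*Power.* Suppose $F(\rho,\rho_1\otimes\rho_2)\le1-\varepsilon$. Completing the square shows that
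$$Q=\max_{Y=Y^*}\big(2\operatorname{tr}Y\Delta-2\operatorname{tr}\Sigma Y^2\big).$$
Restrict $Y$ to be diagonal in a basis that attains the fidelity. In that basis, $\sum_i(\sqrt{A_{ii}}-\sqrt{B_{ii}})^2\ge2n\varepsilon$. By (1),
$$Q\ge\sum_i\frac{\Delta_{ii}^2}{2\Sigma_{ii}}\ge c\sum_i\frac{\Delta_{ii}^2}{B_{ii}+E_{ii}}\ge c'\frac{(n\varepsilon)^2}{n\varepsilon+d_1^2}\ge c''KD .$$
For large $K$, (5) and Chebyshev's inequality show that the test rejects with probability at least $0.9$. ∎

## 5. The lower bounds

### 5.1 A masking lemma

Let $a$ be a multiple of $4$ and let $b$ be even. In this section $D=ab$ and $k=a/4$. Write $\mathbb C^b=\mathbb C^{b/2}\otimes\mathbb C^2$. Draw the following independently:

* $W$, the marginal on $\mathbb C^a$ of a Haar-random unit vector in $\mathbb C^a\otimes\mathbb C^k$;
* $Y$, a Haar-random conjugate of a traceless diagonal $\pm1$ matrix on $\mathbb C^a\otimes\mathbb C^{b/2}$.

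Put $X=Y\otimes Z$, where $Z=\operatorname{diag}(1,-1)$. For $0<\delta\le1/2$, define states on $\mathbb C^a\otimes\mathbb C^b$ by
$$\tau=\Big((1-\delta)W+\delta\frac Ia\Big)\otimes\frac Ib,\qquad \xi=\tau+\frac\delta DX .$$

**Lemma 7.** There is an absolute constant $c_0>0$ such that, whenever $0\le m\le N\le c_0\min\{a^2,D/\delta^2\}$,
$$\big\|\mathbb E[\xi^{\otimes m}\otimes\tau^{\otimes(N-m)}]-\mathbb E[\tau^{\otimes N}]\big\|_1\le0.1.$$

Most eigenvalues of $\tau$ equal $\delta/D$. The proof shows that, after averaging over $W$, the copies behave as if every eigenvalue were at least $1/(4D)$. Step 2 uses Jucys–Murphy formulas for tensor moments, which are also central to [11]. Step 3 extends the quantum Ingster–Suslina computation of [12] to a null hypothesis that is itself a mixture.

*Proof.* Assume $N\ge1$. Call the two averaged states $\Omega'$ and $\Omega$, in the order displayed. Operators on some of the tensor factors are extended by the identity. Let $\mathcal A$ be the algebra spanned by permutations of the $N$ factors $\mathbb C^a$. Let $\Pi\in\mathcal A$ be the central projector onto Young diagrams with at most $k/2$ rows.

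*Step 1: $\Pi$ carries almost all the mass.* The outcome of weak Schur sampling on $N$ identical copies is distributed as the RSK shape of a word of $N$ independent letters drawn from the spectrum (see [3]). The number of rows is the length of the longest strictly decreasing subsequence. With $h=\lfloor k/2\rfloor+1>a/8$, a union bound gives, for small $c_0$,
$$\operatorname{tr}(I-\Pi)\Omega\le\binom Nh\frac1{h!}\le\Big(\frac{e^2N}{h^2}\Big)^h\le64e^2c_0 .\tag{6}$$
The same holds for $\Omega'$, because $\xi$ and $\tau$ have the same marginal on $\mathbb C^a$.

*Step 2: an operator inequality.* For $T\subseteq[N]$ with $|T|=t$, the moment formula for a Haar-random vector gives
$$w_T:=\mathbb EW^{\otimes T}=\frac{\sum_{\kappa\in S_T}k^{\operatorname{cyc}\kappa}\,\kappa}{ak(ak+1)\cdots(ak+t-1)}.$$
Hence, for $i\notin T$,
$$w_{T\cup\{i\}}=w_T\,\frac{k+L}{ak+t},\qquad L=\sum_{l\in T}(l\ i).$$
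The Jucys–Murphy element $L$ commutes with $w_T$. On the irreducible representation $\lambda$, its eigenvalues are contents (column minus row) of boxes of $\lambda$ [13]. On the range of $\Pi$ they are therefore at least $-k/2$. Since $t\le N\le ak$,
$$\Pi w_{T\cup\{i\}}\succeq\frac1{4a}\Pi w_T .$$
For $R\subseteq[N]$, put
$$\Omega_R=\mathbb E\tau^{\otimes R}=b^{-|R|}\sum_{T\subseteq R}(1-\delta)^{|T|}(\delta/a)^{|R\setminus T|}w_T\ \in\mathcal A.$$
Adding an element $i$ to $R$ replaces each $w_T$ by $b^{-1}\big((1-\delta)w_{T\cup\{i\}}+(\delta/a)w_T\big)$. So $\Pi\Omega_{R\cup\{i\}}\succeq\Pi\Omega_R/(4D)$. Iterating gives
$$\Pi\Omega_{S^c}\preceq(4D)^{|S|}\,\Pi\Omega\qquad\text{for all }S\subseteq[N].\tag{7}$$

*Step 3: a second-moment bound.* Let $X_S=\mathbb EX^{\otimes S}$. By independence of $W$ and $X$,
$$\Omega'-\Omega=\sum_{\emptyset\ne S\subseteq[m]}(\delta/D)^{|S|}X_S\Omega_{S^c}.$$
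The operator $\Omega$ is invertible and central in $\mathcal A$. By Schur–Weyl duality, $X_S$ is a sum of elements of $\mathcal A$ tensored with operators on the $\mathbb C^b$ factors. It acts only on the copies in $S$. Thus, for each $S$, the operators $\Pi,\Omega,\Omega_{S^c},X_S$ commute with one another.

Expand $\chi=\operatorname{tr}[\Pi(\Omega'-\Omega)^2\Omega^{-1}]$. Terms with $S\ne S'$ vanish, since they have a traceless tensor factor $Z$ on the qubit of each copy in $S\triangle S'$.

Let $X'$ be an independent copy of $X$, and put $\zeta=\operatorname{tr}(XX')/D$. By (7), a term with $S=S'$ and $|S|=j$ is at most
$$(\delta/D)^{2j}(4D)^j\operatorname{tr}[X_S^2\Omega_{S^c}]=(4\delta^2)^j\,\mathbb E\zeta^j .$$
All moments $\mathbb E\zeta^j=D^{-j}\|\mathbb EX^{\otimes j}\|_2^2$ are nonnegative. Since $\binom mj\le N^j/j!$, we obtain
$$\chi\le\mathbb Ee^{4N\delta^2\zeta}-1 .$$

A function on $U(p)$ that is $\ell$-Lipschitz in the Hilbert–Schmidt norm deviates from its Haar mean by at least $u$ with probability at most $2e^{-(p-2)u^2/(24\ell^2)}$ [14, Theorem 5.17]. Given $X'$, the variable $\zeta$ is such a function, with mean zero, $p=D/2\ge4$ and $\ell=2/\sqrt p$. Hence $\mathbb Ee^{t\zeta}\le e^{Ct^2/D^2}$, and $\chi\le e^{C'c_0^2}-1$.

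By Cauchy–Schwarz, $\|\Pi(\Omega'-\Omega)\|_1\le\sqrt\chi$. Since $\Pi$ commutes with both states, (6) gives
$$\|\Omega'-\Omega\|_1\le\sqrt\chi+128e^2c_0.$$
This is at most $0.1$ for small $c_0$. ∎

### 5.2 Hard instances

Fix $q\in[32\varepsilon,1]$ and put $\delta=16\varepsilon/q\le1/2$. Add one basis vector $|0\rangle$ to $\mathbb C^a$, and define
$$\tilde\tau=q\tau+(1-q)|0\rangle\langle0|\otimes I/b,\qquad\tilde\xi=q\xi+(1-q)|0\rangle\langle0|\otimes I/b .$$
The state $\tilde\tau$ is a product state. The first marginals of $\tilde\xi$ and $\tilde\tau$ agree, and the second marginal of $\tilde\xi$ is at least $I/(2b)$. So $\tilde\xi_1\otimes\tilde\xi_2\succeq\tilde\tau/2$.

Since $\operatorname{rank}W\le a/4$, the subspace $(\ker W\otimes\mathbb C^b)\cap\ker(I+X)$ has dimension at least $D/4$. It has probability $0$ under $\tilde\xi$ and probability at least $q\delta/4=4\varepsilon$ under $\tilde\tau$. Measuring it shows that, for every $W$ and $X$,
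$$\max\big\{F(\tilde\xi,\tilde\tau),\ F(\tilde\xi,\tilde\xi_1\otimes\tilde\xi_2)\big\}\le\sqrt{1-2\varepsilon}\le1-\varepsilon .$$
An equivalence tester must therefore distinguish $(\tilde\tau,\tilde\tau)$ from $(\tilde\xi,\tilde\tau)$. An independence tester must distinguish $\tilde\tau$ from $\tilde\xi$.

Suppose the tester uses $n$ copies in total. The states are block diagonal, so we may reveal which copies lie in $\mathbb C^a\otimes\mathbb C^b$. The law of this set does not depend on $W$, $X$ or the hypothesis. Its size is at most $100qn$ with probability at least $0.99$.

If $100qn\le c_0\min\{a^2,D/\delta^2\}$, Lemma 7 shows that the two average acceptance probabilities differ by at most $0.06<1/3$. A correct tester thus needs
$$n\ge c\min\left\{\frac{a^2}q,\ \frac{ab\,q}{\varepsilon^2}\right\}.\tag{8}$$

**Lower bound in Theorem 1.** For $r\ge10$, take
$$b=2,\qquad a=4\lfloor(r-2)/8\rfloor\ge r/5,\qquad q=\min\{1,32\varepsilon\sqrt r\}.$$
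The states live in dimension $2(a+1)\le r$, and (8) gives $n\ge c\min\{r^{3/2}/\varepsilon,r/\varepsilon^2\}$.

For $r\le9$ the claim is $n=\Omega(1/\varepsilon)$. It follows by considering two pure states with overlap $1-\varepsilon$, whose $n$-th tensor powers have overlap $(1-\varepsilon)^n$. ∎

**Lower bound in Theorem 2.** For $d_1\ge5$, take
$$a=4\lfloor(d_1-1)/4\rfloor,\qquad b=2\lfloor d_2/2\rfloor,\qquad q=\min\{1,32\varepsilon\sqrt{d_1/d_2}\}.$$
Then $a\ge d_1/2$ and $b\ge d_2/2$, so (8) gives $n\ge c\,\mathcal N(\varepsilon)$.

For $d_1\le4$ the claim is again $n=\Omega(1/\varepsilon)$. With $p=2\varepsilon$, the state $(1-p)|00\rangle\langle00|+p|11\rangle\langle11|$ has fidelity $(1-p)^{3/2}+p^{3/2}\le1-\varepsilon$ with the product of its marginals. Distinguishing it from $|00\rangle\langle00|$ takes $\Omega(1/p)$ copies. ∎

## 6. Proof of Corollary 3

The reduction is due to Flammia and O'Donnell [7]; we include it for completeness. Let $\mathcal I=S(\rho\,\|\,\rho_1\otimes\rho_2)$ be the mutual information, and let $\eta=1-F(\rho,\rho_1\otimes\rho_2)$. The standard bound $\mathcal I\ge-2\ln(1-\eta)\ge2\eta$ and Theorem 2 give the lower bound.

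For the upper bound, assume $\eta>0$ and let
$$\sigma=\bigotimes_{i=1}^2\big((1-\eta)\rho_i+\eta I/d_i\big).$$
Then $\sigma\succeq(1-\eta)^2\rho_1\otimes\rho_2$. So $F(\rho,\sigma)\ge(1-\eta)^2$, and $\|\sqrt\rho-\sqrt\sigma\|_2^2\le8\eta$. Also $\sigma\succeq\eta^2I/(d_1d_2)$.

Weight pairs of eigenvalues $x$ of $\rho$ and $y$ of $\sigma$ by squared eigenvector overlaps $w$, as in Section 3.3. We use the scalar inequality from [7],
$$t\ln t-t+1\le(2+\max\{0,\ln t\})(\sqrt t-1)^2\qquad(t\ge0).$$
Since $\sigma$ is a product state,
$$\mathcal I\le S(\rho\|\sigma)=\sum w\Big(x\ln\frac xy-x+y\Big)\le8\eta\Big(2+\ln\frac{d_1d_2}{\eta^2}\Big).$$
Hence $\mathcal I\ge\varepsilon$ forces $\eta\ge c\varepsilon/\log(d_1d_2/\varepsilon)$, and Theorem 2 applies. ∎
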